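\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\rkp}{\mathrm{rank}_{+}}
\newcommand{\rkF}{\mathrm{rank}_{+}^{\F}}
\newcommand{\ER}{\exists\R}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\spn}{\mathrm{span}}

\title{Nonnegative Matrix Factorization Is Universal in Rank Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nonnegative matrix factorization (NMF) writes a nonnegative matrix $M$ as a product $W\cdot H$ of nonnegative matrices. If $M$ is rational and has rank at most~$2$, then an NMF of least inner dimension is easy to find and can be chosen rational. In rank~$4$, irrational entries are known to be necessary. We show that NMF is already universal in rank~$3$. For every real algebraic number $\alpha$ there is a rational matrix of rank~$3$ that has an optimal NMF over a subfield of $\R$ exactly when this subfield contains~$\alpha$.

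We also show that deciding the nonnegative rank of rank-$3$ matrices is complete for the existential theory of the reals under randomized polynomial-time reductions. Even NP-hardness was open for every fixed rank. Both results are in contrast with restricted NMF, which in rank~$3$ has rational optimal solutions computable in polynomial time.
\end{abstract}

\section{Introduction}

A \emph{nonnegative matrix factorization} (NMF) of a nonnegative matrix $M$ is an equation $M=W\cdot H$ in which $W$ and $H$ are nonnegative. The number of columns of $W$ is its \emph{inner dimension}, and the least possible inner dimension is the \emph{nonnegative rank} $\rkp(M)$. This quantity counts latent features in data analysis, and it measures the size of linear programs in polyhedral combinatorics~\cite{Yan}.

Deciding whether $\rkp(M)\le k$ is NP-hard~\cite{Vav}, and takes polynomial time for fixed~$k$~\cite{AGKM}. Much less is known when one fixes the ordinary rank of $M$ instead. In rank at most~$2$ the two ranks agree~\cite{CR}. Gillis and Glineur~\cite{GG} asked whether the problem is NP-hard for fixed rank, and raised the possibility that this happens already in rank~$3$.

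A related question, due to Cohen and Rothblum~\cite{CR}, is whether rational matrices have rational optimal factorizations. Chistikov, Kiefer, Maru\v{s}i\'c, Shirmohammadi, and Worrell~\cite{CKMSW16} settled it for \emph{restricted} NMF, where $W$ must have the same column space as $M$. They gave a polynomial-time algorithm with rational output in rank at most~$3$, and a matrix of rank~$4$ that needs $\sqrt2$. The same authors then found a rank-$4$ counterexample for unrestricted NMF~\cite{CKMSW17}, and Shitov~\cite{ShiHard} independently found one of larger rank. Shitov~\cite{ShiUni} went on to prove a universality theorem: every real algebraic number can be forced, and the NMF problem is complete for $\ER$, the class of problems reducible to the existential theory of the reals. Dobbins, Holmsen, and Miltzow~\cite{DHM} gave a geometric proof for nested polytopes. In both constructions the rank grows with the system being encoded, and \cite{ShiUni} records the complexity in bounded rank as unknown. As far as we know, it was also open whether rank~$3$ ever requires irrational numbers.

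We prove universality in the smallest rank in which it can hold. Our results are the following.
\begin{enumerate}
\item Every bounded system of quadratic inequalities can be encoded in a rational matrix of rank~$3$, simultaneously over all subfields of~$\R$ (Theorem~\ref{thm:main}).
\item Optimal factorizations of rank-$3$ matrices can require any prescribed real algebraic number (Corollary~\ref{cor:field}). This lowers the rank in the irrationality theorem of~\cite{CKMSW17} from $4$ to~$3$, and replaces $\sqrt2$ by an arbitrary algebraic number.
\item For every fixed rank $r\ge3$, the NMF problem is $\ER$-complete under randomized reductions (Corollary~\ref{cor:hard}). This answers the question of Gillis and Glineur, up to the use of randomness.
\end{enumerate}

In rank~$3$ one cannot place gadgets side by side and add up their costs, since a matrix with $n$ rows has nonnegative rank $O(n^{2/3})$~\cite{ShiSub}. We use instead a $d$-dimensional cube all of whose vertices remain vertices in a planar projection. Such cubes go back to Murty~\cite{Mur}, and ours is close to the factorization of distance matrices by Hrube\v{s}~\cite{Hru}. We encode the system in a few coefficients of the cube and choose the others generically. Fiorini, Rothvo{\ss}, and Tiwary~\cite{FRT} and Padrol~\cite{Pad} obtained lower bounds for generic polygons by counting parameters. Our main step shows that, when such a count is nearly tight, it determines the factorization itself. The relations that we use are infinitesimal forms of a classical incidence property of nets of planar quadrilaterals~\cite{BS}. For a different, local use of rigidity in NMF, see~\cite{KK}.

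The proofs of the elementary estimates and of the encoding are in the appendix.

\section{Nonnegative Matrix Factorization}

We write $[n]=\{1,\dots,n\}$, and $\F$ always denotes a subfield of~$\R$.

\subsection{Nonnegative Rank}

For a nonnegative rational matrix $M$, let $\rkF(M)$ be the least inner dimension of an NMF with entries in~$\F$. Thus $\rkF(M)\ge\rkp(M)$.

\begin{quote}
\textbf{NMF problem:} Given a nonnegative rational matrix $M$ and a number $k$, decide whether $\rkp(M)\le k$.
\end{quote}

A \emph{point} is a vector $(X_0,X_1,X_2)\in\R^3$ with $X_0=1$, and a \emph{line} is a nonzero linear form on~$\R^3$. The \emph{slack matrix} of a list of lines and a list of points has the entry $a(x)$ in the row of the line $a$ and the column of the point~$x$. The next lemma is the easy direction of Yannakakis's theorem~\cite{Yan}.

\begin{lemma}\label{lem:yan}
Let $E=\{y\in\R^{1+d}\mid y_0=1,\ f_1(y)\ge0,\dots,f_k(y)\ge0\}$ be a polytope of positive dimension, where the $f_l$ are linear forms, and let $\pi\colon\R^{1+d}\to\R^3$ be linear. Suppose that all listed points lie in $\pi(E)$, all listed lines are nonnegative on $\pi(E)$, and all data are over~$\F$. Then the slack matrix has an NMF over $\F$ of inner dimension~$k$.
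\end{lemma}
\begin{proof}
Write each point as $\pi(y)$ with $y\in E$, and take $(f_l(y))_l$ as its column of~$H$. By Farkas's lemma each form $a\circ\pi$ is a nonnegative combination of the $f_l$; take the coefficients as a row of~$W$. Both steps are linear programs over $\F$, so they have solutions over~$\F$.
\end{proof}

\subsection{Real Algebra}

A \emph{quadratic system} $\Phi$ in the unknowns $\xi_1,\dots,\xi_n$ is a finite list of non-strict polynomial inequalities of degree at most~$2$ with rational coefficients, among them $-1\le\xi_p\le1$ for all $p\in[n]$. We write $|\Phi|$ for its bit-length. Solvability over $\R$ is $\ER$-complete. Indeed, this holds already for equations $x=1$, $x+y=z$, $xy=1$ on the interval $[\frac12,2]$~\cite{AAM}, which can be rescaled.

A tuple of reals is \emph{generic} if its entries are algebraically independent over~$\Q$. Generic tuples are dense. If $\tau$ is generic, then each partial derivative $\partial/\partial\tau_i$ extends from $\Q(\tau)$ to a derivation of the field~$\R$. We also use the following form of quantifier elimination.

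\begin{lemma}[{\cite[Theorem 14.16]{BPR}}]\label{lem:qe}
Let $Z\subseteq\R^\nu$ be defined by an existential formula with $\nu'$ quantified variables and $\sigma$ rational polynomials of degree at most $D\ge2$. Then $Z$ is a Boolean combination of sign conditions on nonzero rational polynomials whose degrees sum to at most $(\sigma D)^{O(\nu\nu')}$.
\end{lemma}

\section{Universality of Rank-3 Matrices}\label{sec:main}

In this section we state the main theorem, construct the matrix, and reduce the proof to two propositions.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a quadratic system~$\Phi$, outputs a nonnegative rational matrix $M$ of rank~$3$ and a number $k$ with the following properties.
\begin{enumerate}
\item[(a)] For every $\F$, if $\Phi$ has a solution over $\F$, then $\rkF(M)\le k$.
\item[(b)] With probability at least $1-2^{-|\Phi|}$, we have $\rkp(M)\ge k$, and $\Phi$ has a solution over every $\F$ for which $\rkF(M)=k$.
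\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:field}
For every real algebraic number $\alpha$ there is a nonnegative rational matrix $M$ of rank~$3$ such that $\rkF(M)=\rkp(M)$ if and only if $\alpha\in\F$.
\end{corollary}
\begin{proof}
After a rational scaling, $|\alpha|<1$. Let $n$ be the degree of~$\alpha$. Impose $\xi_{p+1}=\xi_1\xi_p$ for $p<n$, the minimal polynomial of $\alpha$ as an affine equation in $\xi_1,\dots,\xi_n$, and rational bounds on $\xi_1$ that exclude the other roots. The only real solution is $(\alpha,\dots,\alpha^n)$. Take any output of the algorithm that satisfies~(b).
\end{proof}

\begin{corollary}\label{cor:hard}
For every fixed $r\ge3$, the NMF problem for matrices of rank $r$ is $\ER$-complete under randomized polynomial-time reductions with one-sided error.
\end{corollary}
\begin{proof}
Membership is clear. For hardness, take $\F=\R$ in Theorem~\ref{thm:main}. The direct sum with an identity matrix of order $r-3$ adds $r-3$ to both the rank and the nonnegative rank.
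\end{proof}

Both corollaries are optimal in the rank, because $\rkF(M)=\rk(M)$ whenever $\rk(M)\le2$ \cite[Theorem 4.1]{CR}.

\subsection{A Cube with a Large Shadow}

Let $A\in\R^{d\times d}$ have unit diagonal and let $b,c\in\R^d$. We regard the coordinates $y_0,\dots,y_d$ as linear forms on $\R^{1+d}$, and we define
\begin{gather*}
z_i=b_iy_0-\sum_{j\in[d]}A_{ij}y_j,\qquad
\pi=\Big(y_0,\ \sum_{i\in[d]}y_i,\ \sum_{i\in[d]}c_iy_i\Big),\\
E=\{y\mid y_0=1,\ y_i\ge0,\ z_i\ge0\text{ for all }i\in[d]\}.
\end{gather*}
For $v\subseteq[d]$, let $\eta_v$ be the solution of $y_0=1$, $z_i=0$ for $i\in v$, and $y_i=0$ for $i\in[d]\setminus v$. Put $x_v=\pi(\eta_v)$. We write $v+i$ for $v\cup\{i\}$, and $v^i$ for the symmetric difference of $v$ and~$\{i\}$.

A bar marks objects that belong to the \emph{base values}
\[
\bar b_i=\bar c_i=3^i,\qquad \bar A_{ij}=2\ \ (j<i),\qquad \bar A_{ij}=0\ \ (j>i).
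\]
For $v=\{i_1>i_2>\cdots\}$ let $s(v)=3^{i_1}-3^{i_2}+\cdots$. These are distinct integers in $[0,3^d]$. For a point $x=(1,x',x'')$ we define two lines through~$x$:
\[
a^\pm_{v,x}(X)=X_2-x''X_0-\big(2s(v)\pm\tfrac12\big)(X_1-x'X_0).
\]
We use the three scales
\[
\rho=2^{-d^2},\qquad\delta=2^{-2d^2},\qquad\eps=2^{-3d^2}.
\]
The symbol $O^*(\theta)$ denotes a quantity of maximum norm at most $2^{O(d)}\theta$, with an absolute constant in the exponent. We assume throughout that $d$ exceeds a suitable absolute constant.

\begin{lemma}\label{lem:cube}
We have $\bar x_v=(1,s(v),s(v)^2)$. At $\bar\eta_v$, one of $y_i,\bar z_i$ is zero and the other lies in $[1,3^d]$. If all entries of $A,b,c$ are within $\theta\le\rho$ of the base values, then:
\begin{enumerate}
\item[(a)] $E$ is a combinatorial cube with vertices $\eta_v=\bar\eta_v+O^*(\theta)$, and exactly $d$ of its $2d$ inequalities are tight at each vertex;
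\item[(b)] any three of the points $x_v$ are linearly independent;
\item[(c)] if $x=\bar x_v+O^*(\rho)$ is a point, then $a^\pm_{v,x}(x_u)>0$ for all $u\ne v$.
\end{enumerate}
\end{lemma}

\subsection{The Matrix}

Fix a quadratic system $\Phi$ in $n$ unknowns. Let $\Sigma=[n]\times\{0,\dots,n\}$ and $P=3|\Sigma|+2$. The sets $\{2,3\},\{5,6\},\dots,\{3P-1,3P\}$ are called \emph{pairs}. If $r$ belongs to a pair, then $r^*$ denotes its other element. The entries $A_{rr^*}$ will carry the unknowns. For a real vector $\Delta=(\Delta_r)$, indexed by the paired indices, we write $E(\Delta)$, $\eta_v(\Delta)$, $x_v(\Delta)$ for the objects obtained by adding $\Delta_r$ to $A_{rr^*}$. In other words, $z_r$ is replaced by $z_r-\Delta_ry_{r^*}$.

\paragraph{Two vertices.}
Divide the first $3|\Sigma|$ pairs into consecutive triples of pairs, one triple for each $\sigma\in\Sigma$. Denote the third pair of triple $\sigma$ by $\{i_\sigma<j_\sigma\}$. Let $I$ be the union of the first and third pairs of all triples and of pair number $P-1$. Let $I'$ be the union of the second and third pairs of all triples and of pair number~$P$.

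For $y$ with $y_0=1$ and support in $\{0\}\cup I$, define the affine functions
\[
Y_\sigma=\frac{y_{i_\sigma}-\bar y_\sigma}{\eps},\qquad
Z_\sigma=\frac{\bar z_{j_\sigma}(y)}{\eps\,\bar y_\sigma},\qquad
\text{where }\bar y_\sigma=y_{i_\sigma}(\bar\eta_I).
\]
Define $Y'_\sigma,Z'_\sigma$ in the same way with $I'$ in place of~$I$. We list the following affine \emph{conditions}, for all $\sigma\in\Sigma$ and $p,q\in[n]$.
\begin{itemize}
\item On $I'$: $\;Y'_\sigma=0$ and $Z'_{(p,q)}=Z'_{(p,0)}$.
\item On $I$: $\;Y_{(p,0)}=0$ and $Y_{(p,q)}=Z_{(q,0)}$, together with the inequalities of $\Phi$ in which each monomial $\xi_p$ is replaced by $Z_{(p,0)}$ and each monomial $\xi_p\xi_q$ by $\bar y_{(p,q)}(Z_{(p,q)}-Z_{(p,0)})/\eps$.
\end{itemize}
Split each equation into two inequalities, and give each resulting condition its own index $m\in\{3P+1,\dots,N\}$. The number $N$ does not depend on $\eps$, so we may now set
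\[
J=[N],\qquad t=N^2+N+2,\qquad d=1000\,t.
\]
We make $d$ large enough by repeating inequalities of~$\Phi$.

\paragraph{The parameters.}
Scale condition $m$ to the form $\sum_{r\in K}g_ry_r\ge g_0$, where $K\in\{I,I'\}$ and all $|g_r|,|g_0|\le1$. Set $A_{mr}=2+\eps g_r$ for $r\in K$, and put
\[
x^*_m=\bar x_K+\big(3^m-2s(K)-\eps g_0\big)\,(0,1,3^m).
\]
All other $A_{ij}$ with $i,j\in J$, and all $b_i,c_i$ with $i\in J$, keep their base values. The remaining entries are $b_i,c_i$ for $i\notin J$ and $A_{ij}$ for $i\neq j$ with $\{i,j\}\not\subseteq J$. They form a tuple $\tau$ of $d^2+d+2-t$ \emph{parameters}. It ranges over the open box $\mathcal B$ of radius $\eps$ around the base values.

\paragraph{Points and lines.}
Let $\D$ consist of the sets $v\subseteq[d]$ that contain no pair and satisfy $|v|\le6$ and $|v\cap J|\le2$. This family is closed under subsets, and $\eta_v(\Delta)=\eta_v$ for $v\in\D$.

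For a paired index $r$, let $v(r)=\{r\}$ if $r<r^*$, and $v(r)=\{r-2,r\}$ if $r>r^*$. Let $s_1=s(v(r))$ and $s_2=s(v(r)+r^*)$. The chord through the corresponding base points is $\chi_r=X_2-(s_1+s_2)X_1+s_1s_2X_0$.

We define $M(\tau)$ as the slack matrix of the following points and lines.
\begin{enumerate}
\item[(1)] For $v\in\D$: the point $x_v$ and the two lines $a^\pm_{v,x_v}$.
\item[(2)] For $K\in\{I,I'\}$: the point $\bar x_K$ and the line $a^+_{K,\bar x_K}$.
\item[(3)] For each condition $m$ on $K$: the line $a^+_{K+m,\,x^*_m}$.
\item[(4)] For each paired $r$: the point $\frac12(\bar x_{v(r)}+\bar x_{v(r)+r^*})+(0,0,\delta)$ and the line $\chi_r+\delta X_0$.
\end{enumerate}
For rational $\tau$, this matrix can be computed in polynomial time. We call $\Delta$ \emph{feasible} if all these points lie in $\pi(E(\Delta))$ and all these lines are nonnegative on $\pi(E(\Delta))$. No bound on $\Delta$ is assumed in this definition.

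\begin{proposition}\label{prop:encode}
For every $\tau\in\mathcal B$, the matrix $M(\tau)$ is nonnegative and has rank~$3$. Moreover:
\begin{enumerate}
\item[(a)] if $\Phi$ has a solution over $\F$, then there is a feasible $\Delta$ over $\F$ with $\|\Delta\|_\infty\le\rho$;
\item[(b)] if $\Delta$ is feasible, then $\xi_p=\Delta_{j_{(p,0)}}/\eps$, $p\in[n]$, is a solution of~$\Phi$.
\end{enumerate}
\end{proposition}

The second proposition says that every small factorization comes from one of the polytopes $E(\Delta)$. We write $H_{l,v}$ for the entry of $H$ in row $l$ and in the column of the point~$x_v$.

\begin{proposition}\label{prop:rigid}
Let $\tau\in\mathcal B$ be generic, and let $M(\tau)=W\cdot H$ be an NMF of inner dimension $k\le2d$. Then $k=2d$, and there are a feasible $\Delta$ and a three-element set $C\subseteq[d]\setminus J$ with the following property. For every paired $r$ there is a row $l$ with $H_{l,C}>0$ and
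\begin{equation}\label{eq:read}
\Delta_r=\frac{z_r(\eta_{C+r^*})-z_r(\eta_C)\,H_{l,C+r^*}/H_{l,C}}{y_{r^*}(\eta_{C+r^*})}.
\end{equation}
\end{proposition}

Proposition~\ref{prop:encode} is proved in Appendix~\ref{app}, and Proposition~\ref{prop:rigid} in Section~\ref{sec:rigid}. Together they give the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm picks a random rational $\tau\in\mathcal B$, as specified below, and outputs $M(\tau)$ and $k=2d$. Property~(a) follows from Proposition~\ref{prop:encode}(a) and Lemmas~\ref{lem:yan} and~\ref{lem:cube}.

Call an NMF of $M(\tau)$ of inner dimension $2d$ \emph{faithful} if $H$ has no zero row and if, for some choice of $C$ and of $n$ rows with $H_{l,C}>0$, the right-hand sides of \eqref{eq:read} for $r=j_{(1,0)},\dots,j_{(n,0)}$, divided by $\eps$, solve~$\Phi$. Let $Z$ be the set of $\tau\in\mathcal B$ for which some NMF of inner dimension $2d$ is not faithful. By the two propositions, $Z$ contains no generic tuple.

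For $v\in\D$, the entries of $\eta_v$ and $x_v$ are rational functions of $\tau$ of bounded degree. The data in (2)--(4) are rational constants. After clearing denominators, $Z$ is therefore defined by an existential formula with $d^{O(1)}$ variables and $2^{d^{O(1)}}$ rational polynomials of degree $d^{O(1)}$. Let $G$ be the product of the polynomials given by Lemma~\ref{lem:qe}. Then $G\ne0$ and $\deg G\le2^{d^{O(1)}}$. If some $\tau\in Z$ had $G(\tau)\ne0$, then $Z$ would contain a neighbourhood of $\tau$, and hence a generic tuple. So $G$ vanishes on~$Z$.

The algorithm draws the coordinates of $\tau$ independently and uniformly from dyadic grids whose size is at least $2^{|\Phi|}$ times the above bound on $\deg G$. This takes polynomially many bits, and $G$ need not be computed. By the Schwartz--Zippel lemma~\cite{Sch}, $\tau\notin Z$ with probability at least $1-2^{-|\Phi|}$.

Suppose that $\tau\notin Z$. An NMF of smaller inner dimension could be padded with zeros and would then not be faithful, so $\rkp(M(\tau))\ge2d$. An NMF over $\F$ of inner dimension $2d$ is faithful, and since $\tau$ is rational it gives a solution of $\Phi$ over~$\F$.
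\end{proof}

\section{Generic Shadows Are Rigid}\label{sec:rigid}

This section proves Proposition~\ref{prop:rigid}. A factorization of inner dimension $2d$ has about $d^2$ degrees of freedom, and the generic parameters use up all but $t$ of them. We deduce that the factors obey the linear relations of the cube $E$, first modulo small subspaces and then exactly near a suitable vertex~$C$. There we can identify the rows of $H$ with facets.

Fix a generic $\tau\in\mathcal B$ and an NMF $M=M(\tau)=W\cdot H$ of inner dimension $k\le2d$. Delete every inner index at which $W$ has a zero column or $H$ has a zero row. As we shall prove that $k=2d$ after the deletion, no index is in fact deleted.

\subsection{Counting Parameters}

Let $\cW\subseteq\R^k$ be the row space of $W$, and let $\cH=\{h\in\R^k\mid Wh\in\mathrm{Col}(M)\}$. Then $\cH$ contains $\ker W$ and the columns of $H$, and
\begin{equation}\label{eq:dim}
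\dim\cW+\dim\cH=k+3.
\end{equation}
Write $M=\mathsf{A}\mathsf{X}$, where the rows of $\mathsf A$ are the lines and the columns of $\mathsf X$ are the points. Both factors have rank~$3$. For $h\in\cH$ define $\hat h\in\R^3$ by $Wh=\mathsf A\hat h$. For $w=e^\top W\in\cW$ define the form $\hat w=e^\top\mathsf A$. It is well defined because $\hat w\mathsf X=wH$. These linear maps send the columns of $H$ to the points and the rows of $W$ to the lines, and $\langle w,h\rangle=\hat w(\hat h)$.

For $v\in\D$, let $h_v$ be the column of $H$ that belongs to~$x_v$. Let $\cW_v$ be the span of the two rows of $W$ that belong to $a^\pm_{v,x_v}$. For a form $a$ with $a(x_v)=0$, let $w_v(a)$ be the unique $w\in\cW_v$ with $\hat w=a$. The two rows are nonnegative and orthogonal to $h_v$. Hence every vector of $\cW_v$ has support disjoint from that of~$h_v$.

For $l\in[k]$ and for a derivation $\partial$ of $\R$, applied entrywise, put
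\[
D_l(w,h)=w_lh_l,\qquad B_\partial(w,h)=\hat w(\partial\hat h)-\langle w,\partial h\rangle.
\]
Both are $\R$-bilinear forms on $\cW\times\cH$. For $B_\partial$, note that multiplying $h$ by a scalar $\lambda$ produces the extra term $(\partial\lambda)(\hat w(\hat h)-\langle w,h\rangle)$, which is zero. Since $\partial0=0$, disjointness of supports gives
\begin{equation}\label{eq:B}
D_l(w_v(a),h_v)=0,\qquad B_\partial(w_v(a),h_v)=a(\partial x_v).
\end{equation}
Let $\cE\subseteq\cW\otimes\cH$ be the space of tensors annihilated by all $D_l$ and all~$B_\partial$.

\begin{lemma}\label{lem:count}
We have $\dim\cE\le t$. Each of the spaces $\sum_v\cW_v$ and $\spn\{h_v\}$, where $v\in\D$ and $|v|\le2$, has dimension at least $d-\sqrt{3d}$.
\end{lemma}
\begin{proof}
The forms $D_l$ are linearly independent. Indeed, suppose that $\sum_l\lambda_lD_l=0$, and let $\Lambda=\mathrm{diag}(\lambda)$. Then $\Lambda\cH\subseteq\ker W\subseteq\cH$, so every positive power of $\Lambda$ maps $\cH$ into $\ker W$. The coordinate projection $\Lambda'$ onto the support of $\lambda$ is a linear combination of such powers, so $W\Lambda'H=0$. As $W$ and $H$ are nonnegative, with no zero column and no zero row respectively, $\lambda=0$.

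Extend the partial derivatives with respect to the parameters to derivations of $\R$, and let $\partial$ be a real linear combination of them. Suppose that $B_\partial$ vanishes on $\cW_v\times\{h_v\}$ for all $v\in\D$ with $|v|\le2$. By \eqref{eq:B}, $\partial x_v$ is a multiple of $x_v$. Its zeroth coordinate is $0$, so $\partial x_v=0$. Now every parameter is a rational function over $\Q$ of these points. Namely, $x_{\{i\}}=(1,b_i,b_ic_i)$; the point $x_{\{i,j\}}$ determines the coordinates $y_i,y_j$ of $\eta_{\{i,j\}}$, because $c_i\ne c_j$; and $A_{ij}=(b_i-y_i)/y_j$. Hence $\partial$ annihilates all parameters, and the combination is trivial.

In view of \eqref{eq:B}, we have found $k+d^2+d+2-t$ independent forms. By \eqref{eq:dim},
\[
\dim(\cW\otimes\cH)-k\le\lfloor(k+1)^2/4\rfloor+2\le d^2+d+2,
\]
and so $\dim\cE\le t$.

The same argument shows that the two dimensions in the statement have product at least $d^2+d+2-t$. Their sum is at most $2d+3$. Each of them, say $p$, thus satisfies $(p-d-\frac32)^2\le2d+\frac14+t\le3d$.
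\end{proof}

\subsection{Relations in Three-Dimensional Faces}

By a \emph{square} or a \emph{$3$-face} we mean a face of $E$ of dimension $2$ or $3$ all of whose vertices are indexed by sets in~$\D$. We identify vertices with these sets, and the \emph{span} of a face is the linear span of its vectors~$\eta_u$.

The four vectors $\eta_u$ of a square satisfy a linear relation, unique up to scale, whose coefficients alternate in sign around the square. By Lemma~\ref{lem:cube}(b), $\pi$ is injective on the span of the square, so this is also the unique relation among the four points~$x_u$. The same combination of the four vectors $h_u$ is called the \emph{defect} of the square.

Let $Q=u_0u_1u_2u_3$ be a square of a $3$-face $\Gamma$, listed in cyclic order. Let $Q'$ be the opposite square, with vertices $u'_r=u_r^m$. Let $\zeta\in\{y_m,z_m\}$ be the form that vanishes on $Q'$, let $\zeta'$ be the other one, and put $\zeta_r=\zeta(\eta_{u_r})>0$. For $r=1,2,3$, the vector
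\[
o_r=\zeta_r\eta_{u_{r-1}}-\zeta_{r-1}\eta_{u_r}
\]
is annihilated by $\zeta$ and $\zeta'$. It lies in the span of the \emph{side square} $u_{r-1}u_ru'_ru'_{r-1}$. Hence
\[
o_r=\alpha_r\eta_{u'_{r-1}}+\beta_r\eta_{u'_r}\qquad\text{with }\alpha_r,\beta_r\ne0.
\]
The three vectors $o_r$ lie in the two-dimensional kernel of $\zeta$ on the span of $Q$, and $o_2$ is proportional to neither $o_1$ nor~$o_3$. So there is a unique relation $\sum_r\gamma_ro_r=0$ with $\gamma_1=1$. We have $\gamma_2\ne0$ exactly when $o_1$ and $o_3$ are not proportional.

Let $j$ be the direction of the edges $u_0u_1$ and $u_2u_3$. We claim that
\begin{equation}\label{eq:gamma}
\gamma_2\ne0\quad\text{if }\{m,j\}\not\subseteq J.
\end{equation}
Exchanging $Q$ and $Q'$ only rescales the $o_r$, so assume that $\zeta=z_m$. The spans of the two edges intersect in the multiples of a vector $o$ that does not depend on~$A_{mj}$. Its $j$th coordinate is nonzero, since otherwise $o$ would be a multiple of a vertex of one edge. As $A_{mj}$ is one of the generic parameters, $z_m(o)\ne0$. Thus $o_1$ is not a multiple of $o$, and the claim follows.

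Let $\lambda$ be the line with $\lambda\circ\pi=\zeta$ on the span of~$Q$. On the span of $\Gamma$ we then have
\begin{equation}\label{eq:kappa}
\lambda\circ\pi=\zeta+\kappa\zeta'
\end{equation}
for some $\kappa$. Here $\kappa\ne0$, because $\lambda$ cannot vanish at all four points of~$Q'$. Let $e_r$ be the line that vanishes at $x_{u_{r-1}}$ and $x_{u_r}$ and agrees with $\lambda$ at $x_{u'_r}$. Then $e'_r=\lambda-e_r$ vanishes at $x_{u'_r}$ and at $\pi(o_r)$, hence also at $x_{u'_{r-1}}$. Define
\begin{align*}
T=\sum_{r=1}^3\gamma_r\Big(&\zeta_r\,w_{u_{r-1}}(e_r)\otimes h_{u_{r-1}}-\zeta_{r-1}\,w_{u_r}(e_r)\otimes h_{u_r}\\[-1ex]
&+\alpha_r\,w_{u'_{r-1}}(e'_r)\otimes h_{u'_{r-1}}+\beta_r\,w_{u'_r}(e'_r)\otimes h_{u'_r}\Big).
\end{align*}

\begin{lemma}\label{lem:T}
There are subspaces $V\subseteq\cW$ and $U\subseteq\cH$ of dimension at most $8t$ such that $T\in V\otimes U$ for every choice of $\Gamma$, $Q$, and its cyclic labelling.
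\end{lemma}
\begin{proof}
By \eqref{eq:B}, $D_l(T)=0$. We apply \eqref{eq:B} and the product rule to the two expressions for~$o_r$. The terms in which a coefficient is differentiated vanish, and we obtain
\[
B_\partial(T)=\sum_r\gamma_r(e_r+e'_r)\big(\partial\pi(o_r)\big)
=\sum_r\gamma_r\lambda\big(\partial\pi(o_r)\big)
=\lambda\Big(\partial\sum_r\gamma_r\pi(o_r)\Big)=0.
\]
The third equality uses $\lambda(\pi(o_r))=0$. Hence $T\in\cE$. By Lemma~\ref{lem:count}, at most $t$ of the tensors $T$ span all the others. Each is a sum of eight products, one for each vertex of~$\Gamma$. Let $V$ and $U$ be spanned by their left and right factors.
\end{proof}

We record one way of using this lemma. Suppose that a linear form $f$ on $\cH$ satisfies $f(h_u)=\zeta(\eta_u)$ for all $u\in\Gamma$. Applying $f$ to the right factors of $T$ gives
\begin{equation}\label{eq:edge}
\sum_{r=1}^3\gamma_r\zeta_{r-1}\zeta_r\big(w_{u_{r-1}}(e_r)-w_{u_r}(e_r)\big)\in V.
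\end{equation}
If in addition $f$ vanishes on $U$, then this sum is zero.

\subsection{Relations Modulo Small Subspaces}

We first treat the columns of~$H$.

\begin{lemma}\label{lem:col}
After one vector is added to $U$, the defects of all squares lie in~$U$.
\end{lemma}
\begin{proof}
Let $f$ be a form on $\cH$ that vanishes on~$U$. It suffices to show that $f$ vanishes on all defects as soon as it vanishes on one.

In the setting above, let
\[
k_r=\zeta_rh_{u_{r-1}}-\zeta_{r-1}h_{u_r}-\alpha_rh_{u'_{r-1}}-\beta_rh_{u'_r}
\]
be the defect of the $r$th side square. Apply $f$ to the right factors of $T$, and $w\mapsto\hat w(\pi(o_3))$ to the left factors. At $\pi(o_3)$ we have $e'_r=-e_r$ and $e_3=0$, so
\[
\gamma_1\,e_1(\pi(o_3))\,f(k_1)+\gamma_2\,e_2(\pi(o_3))\,f(k_2)=0.
\]
The lines $e_r$ and $\lambda$ vanish together only on multiples of $\pi(o_r)$. If $\gamma_2\ne0$, both coefficients are therefore nonzero, and $f(k_1)=0$ if and only if $f(k_2)=0$.

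Every $3$-face has a direction outside $J$, by the definition of~$\D$. So \eqref{eq:gamma} applies to any two adjacent squares of a $3$-face, in one of their two orders. Hence $f$ vanishes on all six defects of a $3$-face or on none.

Finally, all squares are connected through $3$-faces. Since $\D$ is closed under subsets, any square can be translated step by step to a square at the vertex~$\emptyset$. There, the squares with directions $\{i,j\}$ and $\{i,m\}$ share a $3$-face whenever $m\notin J\cup\{i,j\}$.
\end{proof}

From now on $\dim U\le8t+1$. The vectors $\eta_\emptyset,\eta_{\{1\}},\dots,\eta_{\{d\}}$ form a basis of $\R^{1+d}$. By Lemma~\ref{lem:col} and induction on $|v|$, the linear map that sends them to $h_\emptyset,h_{\{1\}},\dots,h_{\{d\}}$ sends $\eta_v$ to $h_v$ modulo $U$, for every $v\in\D$.

Call $m\in[d]\setminus J$ \emph{column-good} if $h_{\{m\}}$ does not lie in the span of $U$, $h_\emptyset$, and any five other vectors~$h_{\{i\}}$. If $m$ is column-good and $S\subseteq[d]\setminus\{m\}$ has at most five elements, then there is a form $f$ on $\cH$ with
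\begin{equation}\label{eq:f}
f(U)=0,\qquad f(h_v)=y_m(\eta_v)\quad\text{for all }v\in\D\text{ with }v\subseteq S+m.
\end{equation}
Indeed, it suffices to prescribe these values for $|v|\le1$.

At most $d/3$ indices are not column-good. To see this, consider the $d$ vectors $h_{\{i\}}$ modulo $U$ and~$h_\emptyset$. By Lemma~\ref{lem:count}, their linear relations form a space of dimension at most $\sqrt{3d}+8t+2$. Greedily choose relations with at most six terms, each involving a new index. They are linearly independent. So at most $6(\sqrt{3d}+8t+2)$ indices occur in such short relations, and $N+6(\sqrt{3d}+8t+2)\le d/3$ because $d=1000t$.

We turn to the rows of~$W$.

\begin{lemma}\label{lem:row}
Let $u,u'\in\D$ be adjacent vertices with at most five elements each, and let $a$ be a line through $x_u$ and~$x_{u'}$. Then $w_u(a)-w_{u'}(a)\in V$.
\end{lemma}
\begin{proof}
Take a square $Q=u_0u_1u_2u_3$ with $u_1=u$ and $u_2=u'$ whose largest vertex $S$ has at most five elements. Let $\F_S$ be the field generated by the parameters all of whose indices lie in~$S$. Fix lines $a_r$ over $\F_S$ through $x_{u_{r-1}}$ and $x_{u_r}$. For a form $\mu$ on $\cW$ that vanishes on $V$, put
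\[
\mu_r=\mu\big(w_{u_{r-1}}(a_r)-w_{u_r}(a_r)\big).
\]
We must show that $\mu_2=0$.

Let $m\notin S$ be column-good, and let $\Gamma$ be the $3$-face obtained by extending $Q$ in direction~$m$. Here $\zeta=z_m$ and $\zeta'=y_m$. With $f$ as in \eqref{eq:f}, the form $h\mapsto\lambda(\hat h)-\kappa f(h)$ takes the value $\zeta(\eta_v)$ at $h_v$ for $v\in\Gamma$, by~\eqref{eq:kappa}. So \eqref{eq:edge} holds. Moreover $e_r=(\kappa/\ell_r)\,a_r$, where
\[
\ell_r=\frac{a_r(x_{u_r+m})}{y_m(\eta_{u_r+m})}=a_r(0,1,c_m)+\big(\text{a linear form over $\F_S$ in }(A_{im})_{i\in S}\big).
\]
The second equality holds because $\eta_{v+m}-\eta_v$, for $v=u_r$, is proportional to the vector with $y_m=1$, with coordinates $-(A_{v,v})^{-1}A_{v,m}$ on $v$, and with zeros elsewhere. Thus $(\mu_1,\mu_2,\mu_3)$ is orthogonal to
\[
R(\theta_m)=\big(\gamma_r\zeta_{r-1}\zeta_r/\ell_r\big)_{r=1,2,3},\qquad
\theta_m=\big(b_m,c_m,(A_{mi})_{i\in S},(A_{im})_{i\in S}\big).
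\]
Here $R$ is a rational map over $\F_S$ that is the same for all~$m$. Its numerators $\gamma_r\zeta_{r-1}\zeta_r$ depend only on $b_m$ and $(A_{mi})_{i\in S}$.

For three different column-good $m$, the entries of the tuples $\theta_m$ are algebraically independent over~$\F_S$. The three vectors $R(\theta_m)$ therefore span the linear hull of the image of $R$: a minor that is nonzero as a rational function is nonzero at algebraically independent arguments. Hence $(\mu_1,\mu_2,\mu_3)$ is orthogonal to every value of~$R$.

Keep $b_m$ and $(A_{mi})_{i\in S}$ at their actual values for one $m$, set all $A_{im}$ to zero, and let $c_m=c$ vary. We obtain
\[
\sum_{r=1}^3\frac{\mu_r\gamma_r\zeta_{r-1}\zeta_r}{a_r(0,1,c)}=0\qquad\text{identically in }c.
\]
The line $a_2$ is parallel to neither $a_1$ nor $a_3$, so its denominator is proportional to neither of theirs. Reciprocals of pairwise non-proportional affine functions are linearly independent. Thus $\mu_2\gamma_2=0$, and $\mu_2=0$ by~\eqref{eq:gamma}.
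\end{proof}

The lines through two edges at a vertex $u$ span all forms that vanish at~$x_u$. Lemma~\ref{lem:row} therefore gives
\begin{equation}\label{eq:two}
\cW_u\subseteq V+\cW_{u'}+\cW_{u''}
\end{equation}
whenever $u',u''$ are distinct neighbours of $u$ and all three are members of $\D$ with at most five elements. It also gives vectors $\omega_i\in\cW_{\{i\}}$ with $\cW_{\{i\}}\subseteq V+\cW_\emptyset+\R\omega_i$. By induction,
\begin{equation}\label{eq:omega}
\cW_u\subseteq V+\cW_\emptyset+\spn\{\omega_i\mid i\in u\}\qquad(u\in\D,\ |u|\le5).
\end{equation}

Call $m\in[d]\setminus J$ \emph{row-good} if $\omega_m$ does not lie in the span of $V$, $\cW_\emptyset$, and any five other vectors~$\omega_i$. By \eqref{eq:omega} and Lemma~\ref{lem:count}, the previous count applies again, so at most $d/3$ indices are not row-good. An index is \emph{good} if it is both column-good and row-good. At least $d/3$ indices are good.

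\subsection{Exact Relations}

\begin{lemma}\label{lem:exact}
Let $Q$ be a square whose vertices have at most five elements and all contain a good index~$m$. Then the defect of $Q$ is zero, and for each $u\in Q$ the space $\cW_u$ lies in the sum of the spaces of the other three vertices.
\end{lemma}
\begin{proof}
Let $Q'$ be obtained by removing $m$ from the vertices of $Q$, and let $S$ be its largest vertex. In the $3$-face $Q\cup Q'$ we have $\zeta=y_m$.

Since $m$ is row-good, some form $\mu$ on $\cW$ vanishes on $V$, on $\cW_\emptyset$, and on $\omega_i$ for all $i\in S$, but not on~$\omega_m$. By \eqref{eq:omega}, it vanishes on $\cW_u$ for all $u\subseteq S$.

It does not vanish on any $\cW_u$ with $m\in u\subseteq S+m$. Otherwise take a smallest such $u$ on which it does. Then $u\ne\{m\}$, so there is $i\in u\cap S$. The vertex $u\setminus\{i\}$ has the neighbours $u$ and $u\setminus\{i,m\}$. By \eqref{eq:two}, $\mu$ vanishes on $\cW_{u\setminus\{i\}}$, contrary to the choice of~$u$.

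We can thus label $Q$ so that $\mu(w_{u_0}(e_1))\ne0$. Applying $\mu$ to the left factors of $T\in V\otimes U$ gives a linear relation among $h_{u_0},\dots,h_{u_3}$ in which $h_{u_0}$ has a nonzero coefficient. The points $x_{u_r}=\hat h_{u_r}$ satisfy the same relation, so it is the relation that defines the defect. The defect is therefore zero.

For the second statement take $f$ as in~\eqref{eq:f}. The sum in \eqref{eq:edge} is then zero, so $w_{u_0}(e_1)\in\cW_{u_1}+\cW_{u_2}+\cW_{u_3}$. This holds for every labelling of $Q$, and hence for both edges at any given vertex.
\end{proof}

\subsection{Recovering the Cube}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Let $C$ consist of three good indices. Whenever $i\ne j$ and $\{i,j\}$ is not a pair, Lemma~\ref{lem:exact} applies to the square $Q_{ij}$ with vertices $C$, $C^i$, $C^j$, and $C^{ij}=(C^i)^j$.

The vectors $\eta_C,\eta_{C^1},\dots,\eta_{C^d}$ form a basis of $\R^{1+d}$. For $l\in[k]$, let $f_l$ be the linear form with $f_l(\eta_u)=H_{l,u}$ on this basis. Since the defects vanish, the same equation holds on every square~$Q_{ij}$. In particular, $f_l$ is nonnegative there. Checking on the basis, we also get
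\begin{equation}\label{eq:comb}
\hat w\circ\pi=\sum_lw_lf_l\qquad\text{for all }w\in\cW.
\end{equation}

Call $l$ \emph{active} at $u$ if $w_l\ne0$ for some $w\in\cW_u$. For a vertex $u$ of $Q_{ij}$ we have the following rule.
\begin{quote}
$(*)$ If $l$ is active at $u$, then $f_l$ vanishes at $u$ and at one of the two neighbours of $u$ in~$Q_{ij}$.
\end{quote}
Indeed, $f_l$ vanishes wherever $l$ is active, and by Lemma~\ref{lem:exact} the index $l$ is active at a second vertex of the square. If this vertex is opposite to $u$, then the nonnegative form $f_l$ vanishes on the whole square.

For $i\in[d]$, let $\varphi_i$ be the one of $y_i,z_i$ that vanishes at $C$, and let $\psi_i$ be the other. For paired $i$ we have $\varphi_i=y_i$ and $\psi_i=z_i$.

\emph{The facets that avoid $C$.}
Let $\cG_i=\spn\{\psi_i\}$ for unpaired $i$, and $\cG_i=\spn\{z_i,y_{i^*}\}$ for paired~$i$. This is the space of forms that vanish at $C^i$ and at every $C^{ij}$ for which $\{i,j\}$ is not a pair. By~$(*)$,
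\begin{equation}\label{eq:G}
\text{if $l$ is active at $C^i$ and $f_l(\eta_C)>0$, then $f_l\in\cG_i$.}
\end{equation}

For $i\ne j$, no form that is positive at $C$ lies in both $\cG_i$ and~$\cG_j$. If $\{i,j\}$ is not a pair, such a form would vanish at three vertices of $Q_{ij}$, and so also at~$C$. If $\{i,j\}$ is a pair, then $z_i$ and $z_j$ would be proportional modulo $y_i$ and~$y_j$. This would give $A_{im}/b_i=A_{jm}/b_j$ for $m\notin J$, contrary to genericity.

The lines of type (1) at $C^i$ are positive at~$x_C$. So for each $i$ there is an index $l_i$ as in \eqref{eq:G}, and these $d$ indices are distinct. For unpaired $i$, the form $f_{l_i}$ is a positive multiple of~$\psi_i$. For paired $i$, it is a positive multiple of $z_i-\Delta_iy_{i^*}$ for some real~$\Delta_i$. This defines $\Delta$, and evaluation at $C$ and $C+i^*$ gives~\eqref{eq:read}.

\emph{The facets through $C$.}
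Let $i$ be unpaired. The lines of type (1) at $C$ are positive at $x_{C^i}$, so some $l$ active at $C$ has $f_l(\eta_{C^i})>0$. By $(*)$, $f_l$ vanishes at all other neighbours of $C$. It is thus a positive multiple of~$\varphi_i$.

Let $\{i,j\}$ be a pair, and let $\Pi=\spn\{\eta_C,\eta_{C^i},\eta_{C^j}\}$. The map $\pi$ is injective on $\Pi$. By \eqref{eq:comb}, at each of the vertices $C$, $C^i$, $C^j$, the forms $f_l$ with active $l$ have rank at least two on~$\Pi$. So two indices active at $C$ have forms that are nonzero on~$\Pi$. By $(*)$, these forms lie in $\spn\{y_i,y_j\}$.

We have found $d$ further indices. They are distinct from each other and from the $l_i$. Hence $k=2d$, and there are no other indices.

It remains to identify the two forms found for the pair $\{i,j\}$. Among the indices active at $C^i$, only $l_i$ can have a form positive at $C$, by \eqref{eq:G}. So some other index active at $C^i$ has a form that vanishes at $C$ and $C^i$ and is nonzero on~$\Pi$. This is one of our two forms, and it must be a positive multiple of~$y_j$. By symmetry, the other is a positive multiple of~$y_i$.

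Thus $f_1,\dots,f_{2d}$ are, up to order and positive factors, the forms that define $E(\Delta)$.

\emph{Feasibility.}
The map $\Theta=(f_l)_l\colon\R^{1+d}\to\R^{2d}$ is injective. It sends our basis to the corresponding vectors $h_u$. So its image lies in $\cH$, and $\widehat{\Theta y}=\pi(y)$.

The index $l_i$ is active at $C^i$. It is not active at $C$, where its form is positive, nor at any other $C^j$, by~\eqref{eq:G}. Hence $\dim\cW\ge\dim\cW_C+d=d+2$. By \eqref{eq:dim}, $\dim\cH\le d+1$, and so $\cH$ is the image of~$\Theta$.

Every column of $H$ now has the form $\Theta y\ge0$, where $\pi(y)$ is the corresponding point. Then $y_0=1$ and $y\in E(\Delta)$. Every line is nonnegative on $\pi(E(\Delta))$, by \eqref{eq:comb} applied to its row of~$W$. Hence $\Delta$ is feasible.
\end{proof}

\section{Conclusion and Future Work}

Rank~$3$ is the threshold for nonnegative factorization. Below it, optimal factorizations are rational and easy to compute. From rank~$3$ on, they can require any real algebraic number, and the decision problem is $\ER$-complete under randomized reductions. The positive result of~\cite{CKMSW16} for rank~$3$ thus depends essentially on the restriction of the column space.

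We do not obtain a deterministic reduction. Randomness is used only to choose a rational point outside the hypersurface $G=0$, and we do not know how to construct such a point in polynomial time. Our matrices are also very large, and it would be interesting to have a small explicit rank-$3$ matrix that requires irrationality. Finally, our factorizations are far from restricted, so they do not decide whether restricted NMF is universal in rank~$4$.

\appendix
\section{Proofs of Section~\ref{sec:main}}\label{app}

\subsection{Proof of Lemma~\ref{lem:cube}}

Let $y=\bar\eta_v$ and $S_i=y_1+\dots+y_i$. We have $y_i+\bar z_i=3^i-2S_{i-1}$. Thus $S_i=S_{i-1}$ for $i\notin v$, and $S_i=3^i-S_{i-1}$ for $i\in v$. By induction, $0\le S_i\le3^i$. Hence $S_d=s(v)$ and $y_i+\bar z_i\in[1,3^d]$. All entries of $\bar A+\bar A^\top$ equal~$2$, so
\[
0=\sum_iy_i\bar z_i=\sum_i3^iy_i-s(v)^2.
\]
This gives the formula for~$\bar x_v$.

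The inverse of a principal submatrix of $\bar A$ has entries in $\{0,1,\pm2\}$. So the perturbation changes $\eta_v$, $x_v$, and the values $z_i(\eta_v)$ by $O^*(\theta)$. Each $\eta_v$ is therefore a vertex at which exactly $d$ inequalities are tight, and its $d$ edges lead to the vertices~$\eta_{v^i}$. The graph of a pointed polyhedron is connected, so there are no other vertices and no unbounded edges. This proves~(a).

At the base values, the determinants in (b) are nonzero integers. The values in (c) are $e^2\mp e/2\ge\frac12$, where $e=s(u)-s(v)$ is a nonzero integer. Both change by only $O^*(\rho)$. \qed

\subsection{Proof of Proposition~\ref{prop:encode}}

We first note that no value $s(u)$ lies strictly between $s(v(r))$ and $s(v(r)+r^*)$. The sets with maximum $i+1$ take the values $3^{i+1}-s(u)$ for $u\subseteq[i]$. These exceed all values on subsets of $[i]$, and are smaller than all values on sets with a larger maximum. Hence $s(\{i\})$ and $s(\{i,i+1\})$ are consecutive, which settles the case $r<r^*$. The other case follows by taking $i=r-2$ and reflecting by $s\mapsto3^r-s$. Consequently
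\begin{equation}\label{eq:chord}
1\le\chi_r(\bar x_u)\le9^d\qquad\text{for }u\notin\{v(r),\,v(r)+r^*\}.
\end{equation}

\begin{lemma}\label{lem:small}
If $\Delta=O^*(\eps)$, then the points of types (1) and (4) lie in $\pi(E(\Delta))$, and the lines of these types are nonnegative on it.
\end{lemma}
\begin{proof}
For type (1) this is Lemma~\ref{lem:cube}(c). A line of type (4) has value at least $\delta-O^*(\eps)>0$ at every $x_u(\Delta)$. A point of type (4) lies in the base triangle with vertices $v(r)$, $v(r)+r^*$, and $\emptyset$, and its barycentric coordinates are at least $9^{-d}\delta$. Passing to the points $x_u(\Delta)$ changes these coordinates by $O^*(\eps)$.
\end{proof}

Take $\Delta=0$. Then $x_K=\bar x_K$ for $K\in\{I,I'\}$, and $x^*_m=\bar x_{K+m}+O^*(\eps)$. By the preceding proof, every listed point is a convex combination of points $x_u$ with $u$ not of the form $K+m$. By Lemmas~\ref{lem:cube}(c) and~\ref{lem:small}, every listed line is nonnegative at all such~$x_u$. So $M(\tau)$ is nonnegative. The points and the lines of type (1) already span spaces of dimension~$3$, so its rank is~$3$.

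Next we interpret types (2) and~(3).

\begin{lemma}\label{lem:cond}
Let $\|\Delta\|_\infty\le\rho$ and $K\in\{I,I'\}$. The point and the line of type (2) for $K$ both meet the requirements of feasibility if and only if $x_K(\Delta)=\bar x_K$. In that case, the line of a condition on $K$ is nonnegative on $\pi(E(\Delta))$ if and only if $\eta_K(\Delta)$ satisfies the condition.
\end{lemma}
\begin{proof}
The line of type (2) vanishes at $\bar x_K$ and is positive at every $x_u(\Delta)$ with $u\ne K$. If it is also nonnegative at $x_K(\Delta)$, then $\bar x_K$ is a convex combination of these points only when it equals $x_K(\Delta)$. The converse is immediate.

Let $m$ be the index of the condition, and let $y=\eta_K(\Delta)$. Since $A_{rm}=0$ for $r\in K$, the vertex $\eta_{K+m}(\Delta)$ differs from $y$ only in its $m$th coordinate, which is
\[
3^m-2s(K)-\eps\sum_{r\in K}g_ry_r.
\]
Thus $x_{K+m}(\Delta)$ lies on the ray from $\bar x_K$ in direction $(0,1,3^m)$. The line of the condition is positive at all other vertices, including $\bar x_K$, and it meets the ray at~$x^*_m$. So it is nonnegative at $x_{K+m}(\Delta)$ exactly when $\sum_rg_ry_r\ge g_0$.
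\end{proof}

Type (4) serves to keep $\Delta$ small.

\begin{lemma}\label{lem:range}
Every feasible $\Delta$ satisfies $\|\Delta\|_\infty\le\rho$.
\end{lemma}
\begin{proof}
Fix a paired index $r$, let $v=v(r)$, and let $y^\circ$ be the midpoint of $\bar\eta_v$ and $\bar\eta_{v+r^*}$. Then $y^\circ_{r^*}\ge\frac12$. Put $\varphi_i=\bar z_i$ for $i\in v$, and $\varphi_i=y_i$ for $i\in[d]\setminus v$. These forms are a basis of the forms that vanish at~$\bar\eta_v$. Evaluating at the neighbours of $v$ and using \eqref{eq:chord}, we get
\begin{equation}\label{eq:mult}
\chi_r\circ\bar\pi=\sum_{i\ne r^*}\nu_i\varphi_i,\qquad3^{-d}\le\nu_i\le9^d.
\end{equation}

\emph{Upper bound.}
Suppose that $\Delta_r\ge0$. Let $y\in E(\Delta)$ project to the point of type (4) for~$r$. Its coordinates $y_1,\dots,y_d$ are nonnegative, and their sum equals that of $y^\circ$, which is at most~$3^d$. Hence $\sum_{i\neq r^*}\nu_i\varphi_i(y)=\delta+O^*(\eps)$. We also have
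\[
\varphi_r(y)\ge\Delta_ry_{r^*}-O^*(\eps).
\]
The other element of $v$, if there is one, is unpaired. So $\varphi_i(y)\ge-O^*(\eps)$ for all $i\ne r^*$, whatever the other entries of $\Delta$ are. By \eqref{eq:mult}, all these values are $O^*(\delta)$.

Thus $y$ is within $O^*(\delta)$ of the affine hull of the edge from $\bar\eta_v$ to $\bar\eta_{v+r^*}$. The coordinate sum changes by at least $1$ along this edge, so $y=y^\circ+O^*(\delta)$. Therefore $y_{r^*}\ge\frac14$ and $\Delta_r=O^*(\delta)$. We conclude that every entry of $\Delta$ is at most $O^*(\delta)$.

\emph{Lower bound.}
Suppose that $\Delta_r<-\rho$. Obtain $y$ from $y^\circ$ by increasing the $r$th coordinate by~$\rho/4$. We check that $y\in E(\Delta)$. It is nonnegative and supported in $\{0\}\cup J$. Inequality $r$ has slack $-\rho/4-\Delta_ry^\circ_{r^*}>0$. If $r-2\in v$, then inequality $r-2$ remains tight. For $i\notin v$ we have $\bar z_i(y^\circ)\ge\frac12$, so by the upper bound inequality $i$ has slack at least $\frac12-O^*(\rho)>0$.

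Since $\pi(y)=\bar\pi(y)$, equation \eqref{eq:mult} shows that the line of type (4) has the value $\delta-\nu_r\rho/4<0$ at~$\pi(y)$. This contradicts feasibility.
\end{proof}

We can now prove the two parts of the proposition. For $K\in\{I,I'\}$, the vertex $y=\eta_K(\Delta)$ is characterized by $y_0=1$, by its support, and by
\begin{equation}\label{eq:vertex}
\bar z_r(y)=\Delta_ry_{r^*}\qquad(r\in K).
\end{equation}
Taking $r=j_\sigma$, we find that
\begin{equation}\label{eq:Z}
Z_\sigma=\frac{\Delta_{j_\sigma}}{\eps}\Big(1+\frac{\eps Y_\sigma}{\bar y_\sigma}\Big)\qquad\text{at }\eta_I(\Delta).
\end{equation}
The same identity holds for the primed quantities at $\eta_{I'}(\Delta)$.

\begin{proof}[Proof of part (b)]
By Lemmas~\ref{lem:range} and~\ref{lem:cond}, all conditions hold. By \eqref{eq:Z}, those on $I'$ give $\Delta_{j_{(p,q)}}=\Delta_{j_{(p,0)}}=\eps\xi_p$. Those on $I$ then give, in turn,
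\[
Z_{(p,0)}=\xi_p,\qquad Y_{(p,q)}=\xi_q,\qquad \bar y_{(p,q)}\big(Z_{(p,q)}-Z_{(p,0)}\big)/\eps=\xi_p\xi_q.
\]
The remaining conditions on $I$ are therefore the inequalities of~$\Phi$.
\end{proof}

\begin{proof}[Proof of part (a)]
Let $\xi\in\F^n$ solve $\Phi$, and put $\xi_0=0$. For $\sigma=(p,q)$ set $\Delta_{i_\sigma}=0$ and $\Delta_{j_\sigma}=\eps\xi_p$.

We construct a vector $y$ over $\F$ with $y_0=1$ and support $\{0\}\cup I$, going through the triples in increasing order. In the first pair of triple $\sigma=(p,q)$, give the lower coordinate its value in~$\bar\eta_I$. Choose the upper coordinate so that the sum of the coordinates $y_1,y_2,\dots$ chosen so far differs from its value in $\bar\eta_I$ by $-\eps\xi_q/2$. Define $y_{i_\sigma}$ and $y_{j_\sigma}$ by~\eqref{eq:vertex}. This gives $y_{i_\sigma}=\bar y_\sigma+\eps\xi_q$. After the last triple, choose the two coordinates of pair $P-1$ so that $\bar\pi(y)=\bar x_I$.

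The partial sum is reset in each triple, and $|\xi_p|\le1$ for all $p$. Hence $y=\bar\eta_I+O^*(\eps)$. For $r\in I\setminus I'$, define $\Delta_r=\bar z_r(y)/y_{r^*}$, which is $O^*(\eps)$. Then \eqref{eq:vertex} holds throughout $I$, so $\eta_I(\Delta)=y$.

Treat $I'$ in the same way, using the second pairs and pair $P$, and with $0$ in place of~$\xi_q$. This defines the remaining entries of~$\Delta$.

Now $x_K(\Delta)=\bar x_K$ for both vertices, $Y_{(p,q)}=\xi_q$, and $Y'_\sigma=0$. By \eqref{eq:Z}, all conditions hold. Since $\Delta=O^*(\eps)$, we have $\|\Delta\|_\infty\le\rho$, and Lemmas~\ref{lem:small} and~\ref{lem:cond} show that $\Delta$ is feasible.
\end{proof}

\end{document}
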